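\documentclass[letterpaper,11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Stab}{Stab}
\newcommand{\bits}{\{-1,1\}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ip}[1]{\left\langle #1\right\rangle}

\title{Useless Predicates with Perfect Completeness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Austrin and H{\aa}stad call a predicate $P$ \emph{useless} if, given an almost satisfiable instance of Max-$P$, no efficient algorithm beats a random assignment for any objective applied to the same tuples of literals. They characterized the useless predicates under the Unique Games Conjecture, and left open the case of completely satisfiable instances.

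We settle that case for all predicates that are invariant under a pairwise independent group of sign changes. Assuming only $\mathrm{P}\ne\mathrm{NP}$, such a predicate is useless on satisfiable instances if and only if it implies no parity constraint. It follows that satisfiable Boolean Max-$k$-CSP is NP-hard to approximate within $2k^2/2^k+\epsilon$. The best previous NP-hardness, due to Huang, was $2^{\tilde O(k^{1/3})}/2^k$.

We also show, using the recent hardness theorem for $4$-to-$1$ games, that almost all predicates are useless on satisfiable instances.
\end{abstract}

\section{Introduction}

An instance of Max-$P$, for a predicate $P:\bits^k\to\{0,1\}$, is a list of $k$-tuples of literals, and one seeks an assignment under which $P$ accepts as many tuples as possible. For many predicates it is hard to do noticeably better than a random assignment. Austrin and H{\aa}stad \cite{AH13} introduced a stronger form of this hardness. They let the algorithm be judged by any function $Q:\bits^k\to\R$ of the same tuples, and they call $P$ \emph{useless} if the promise that a fraction $1-\epsilon$ of the constraints can be satisfied does not help for any $Q$. Their main theorem reads as follows.

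\begin{theorem}[\cite{AH13}]\label{thm:ah}
Under the Unique Games Conjecture (UGC), $P$ is useless if and only if $P^{-1}(1)$ supports a pairwise independent distribution.
\end{theorem}

The hardness here comes from Austrin and Mossel \cite{AM09}. Chan \cite{Cha16} later obtained it from $\mathrm{P}\neq\mathrm{NP}$ when the distribution is uniform on a subgroup. A proof of the UGC has now been announced by OpenAI \cite{Ope26a}, and it removes the conjecture from Theorem~\ref{thm:ah} altogether.

All of these results give up an $\epsilon$ in the promise. In this paper we study the strongest promise, that every constraint can be satisfied. This is one of the directions left open in \cite{AH13}.

\begin{defn}
The predicate $P$ is \emph{useful on satisfiable instances} for $Q:\bits^k\to\R$ if there are an $\epsilon>0$ and a polynomial time algorithm which, on every satisfiable instance of Max-$P$, finds an assignment for which the average of $Q$ over the tuples is at least $\E_{x\in\bits^k}[Q(x)]+\epsilon$. If there is no such $Q$, then $P$ is \emph{useless on satisfiable instances}.
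\end{defn}

We assume $\mathrm{P}\ne\mathrm{NP}$ throughout. Pairwise independence is still necessary for uselessness, since the algorithm of \cite{AH13} applies to satisfiable instances. It is no longer sufficient: parity of three bits supports a pairwise independent distribution, but satisfiable instances are solved by Gaussian elimination. Unique games do not offer a direct route to hardness either, as satisfiable unique games are easy.

Our main theorem says that, for predicates with enough symmetry, Gaussian elimination is the only new obstacle. We view $\bits^k$ as a group under coordinatewise multiplication, and call a subgroup $C$ \emph{pairwise independent} if the uniform distribution on $C$ is. We say that $P$ \emph{implies a parity} if $\prod_{i\in W}x_i$ is constant on $P^{-1}(1)$ for some non-empty $W\subseteq[k]$.

\begin{theorem}\label{thm:main}
Suppose that $P(cx)=P(x)$ for all $x$ and all $c$ in a pairwise independent subgroup $C$. Then $P$ is useless on satisfiable instances if and only if it does not imply a parity.
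\end{theorem}

The hardness passes to every predicate that accepts a superset of $P^{-1}(1)$. The proof uses neither the UGC nor any result on $d$-to-$1$ games. In its general form, Theorem~\ref{thm:dist}, it also contains the Boolean case of Chan's theorem.

\paragraph{Sparse predicates}
How few strings can a predicate accept and still be hard on satisfiable instances? H{\aa}stad and Khot \cite{HK05} achieved $2^{O(\sqrt k)}$. Huang \cite{Hua14} improved this to $2^{\tilde O(k^{1/3})}$, which as far as we know is the best NP-hardness result to date. Theorem~\ref{thm:main} gives a polynomial bound.

\begin{theorem}\label{thm:sparse}
For every $k\ge3$ there is a $k$-ary predicate that accepts at most $2k^2$ strings and is useless on satisfiable instances. For every $\epsilon>0$ it is NP-hard to distinguish satisfiable instances of this predicate from instances in which no assignment satisfies more than a fraction $2k^2/2^k+\epsilon$ of the constraints.
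\end{theorem}

Thus NP has PCPs with $k$ non-adaptive bit queries, perfect completeness and soundness $2k^2/2^k+\epsilon$. This is optimal up to a factor $O(k)$, by Trevisan's $(k+1)/2^k$-approximation for satisfiable instances \cite{Tre00}. Polynomial bounds were previously known under conjectures. Brakensiek and Guruswami \cite{BG17} obtained $O(k^2)/2^k$ from their V Label Cover conjecture, and the Rich $2$-to-$1$ Conjecture gives $O(k)/2^k$ \cite{BKT17,BKLM21}. To our knowledge both conjectures remain open.

\paragraph{Random predicates}
A typical predicate has no symmetries, so Theorem~\ref{thm:main} does not apply to it directly. It does support a pairwise independent distribution \cite{AH11}, and we show that the conclusion of Theorem~\ref{thm:ah} then survives the stronger promise.

\begin{theorem}\label{thm:random}
Let $P$ accept each string of $\bits^k$ independently with probability $p\ge2^{-k/400}$. With probability $1-o(1)$ as $k\to\infty$, $P$ is useless on satisfiable instances.
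\end{theorem}

This theorem, and only this one, relies on the recent preprint of Fei, Minzer and Wang \cite{FMW26} on $4$-to-$1$ games with perfect completeness. The corresponding result for $2$-to-$1$ games has been announced in \cite{Ope26b}. The test we use for it is modelled on that of O'Donnell and Wu \cite{OW09}.

\paragraph{Techniques}
Chan's verifier takes a direct sum of several long code tests, each with its own noise. The honest proof may then be hit by noise in many summands at once, and Huang regains perfect completeness by accepting all the resulting error patterns. We instead take a direct sum of a very large number of summands and put noise in exactly one. The noisy summand lives on a random layer of a layered Label Cover instance \cite{DGKR05}, and the others take values in $C$. The idea of hiding a special coordinate among many ordinary ones comes from the covering property of Khot and Safra \cite{KS13}, which is also central in \cite{KMS17,FMW26}.

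The difficulty is that all tables in our test are read on the same layer, so that no constraint of Label Cover is tested directly. Consistency is recovered in two steps. First, Cauchy--Schwarz over the position of the noisy summand replaces an arbitrary table by a correlation function of bounded order. Second, we prove that such a function cannot correlate with mutually inconsistent characters on many layers (Lemma~\ref{lem:chain}). That lemma is proved by the repeated Cauchy--Schwarz familiar from the theory of Gowers norms \cite{Gow01}. We also use a theorem of Bhangale, Khot, Liu and Minzer \cite{BKLM24}, and a hybrid argument in the style of \cite{Mos10,Cha16}.

\section{Preliminaries}

Throughout, $k\ge3$ is a constant and $P$ accepts at least one string. The $k$ literals of a tuple belong to distinct variables, and an instance may list a tuple several times. A probability distribution on tuples with rational probabilities and a polynomially bounded common denominator can therefore be written as an instance.

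An assignment \emph{induces} a distribution on $\bits^k$, namely the value of a random tuple. We write $\chi_W(x)=\prod_{i\in W}x_i$. A distribution on a product of finite sets is \emph{pairwise independent} if its marginal on any two coordinates is uniform.

\begin{defn}
An instance is \emph{$\epsilon$-unbiased} if $|\E[\chi_W]|\le\epsilon$ for every non-empty $W\subseteq[k]$ and every induced distribution. The predicate $P$ is \emph{gap-useless} if for every $\epsilon>0$ there is a polynomial time reduction from 3SAT that maps satisfiable formulas to satisfiable instances of Max-$P$, and unsatisfiable formulas to $\epsilon$-unbiased instances.
\end{defn}

The next notion is due to Bhangale, Khot and Minzer \cite{BKM25}.

\begin{defn}
A distribution $\nu$ on $\Omega_1\times\dots\times\Omega_k$ has an \emph{Abelian embedding} if there are maps $\sigma_i$ from $\Omega_i$ to an Abelian group, not all constant, such that $\sum_i\sigma_i(x_i)=0$ on the support of $\nu$.
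\end{defn}

A distribution $\mu$ on $\bits^k$ is \emph{$C$-invariant} if $\mu(cx)=\mu(x)$ for all $c\in C$. It is then a mixture of uniform distributions on cosets of $C$, and so it is pairwise independent whenever $C$ is.

\section{Some Easy Facts}

We first check that gap-uselessness gives all the conclusions we want.

\begin{lemma}\label{lem:gap}
Let $P$ be gap-useless and let $P'$ accept every string that $P$ accepts. Then $P'$ is useless on satisfiable instances. Moreover, for every $\epsilon>0$ it is NP-hard to distinguish satisfiable instances of Max-$P'$ from instances of value at most $\E[P']+\epsilon$.
\end{lemma}

\begin{proof}
The same reductions show that $P'$ is gap-useless. If an assignment has all its non-trivial biases at most $\delta$, then by the Fourier expansion of $Q$ it gives $Q$ an average within $2^k\delta\max|Q|$ of $\E[Q]$. Taking $Q=P'$ proves the second claim. If $P'$ were useful for some $Q$, then for a small enough $\delta$ the algorithm would produce a bias above $\delta$ on every satisfiable instance. This is impossible on a $\delta$-unbiased instance, so we could decide 3SAT.
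\end{proof}

The argument also applies when the algorithm may choose a bounded $Q$ after seeing the instance. Our results thus hold for the adaptive notion of \cite{AH13} as well.

\begin{lemma}\label{lem:gauss}
If $P$ implies a parity, then $P$ is useful on satisfiable instances.
\end{lemma}

\begin{proof}
Suppose that $\chi_W=s$ on $P^{-1}(1)$, and let $Q=s\chi_W$. Asking that $Q=1$ on every tuple gives a linear system over $\F_2$, which is solvable when the instance is satisfiable. Any solution has average $1$, while $\E[Q]=0$.
\end{proof}

In the presence of a pairwise independent group, parities account for all Abelian embeddings.

\begin{lemma}\label{lem:embed}
Let $C$ be pairwise independent and let $\mu$ be $C$-invariant. If no $\chi_W$ with $W\ne\emptyset$ is constant on the support of $\mu$, then $\mu$ has no Abelian embedding.
\end{lemma}

\begin{proof}
Suppose that $(\sigma_i)$ is an embedding. The elements $\sigma_i(-1)-\sigma_i(1)$ generate a non-trivial finitely generated Abelian group, and this group maps onto $\mathbb{Z}_p$ for some prime $p$. We get $a_1,\dots,a_k\in\mathbb{Z}_p$, not all zero, such that $\sum_{i:x_i=-1}a_i$ is constant on the support. For $p=2$ this is a constant parity.

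For odd $p$ it follows that $\sum_i a_ix_i$ is constant modulo $p$ on the support. Multiply by $x_h$ and sum over a coset of $C$ contained in the support. Pairwise independence leaves $|C|a_h\equiv0\pmod p$. As $|C|$ is a power of two, $a_h=0$ for every $h$, a contradiction.
\end{proof}

\section{The Main Uselessness Result}

Our main hardness result specifies the whole distribution induced by the good assignment. Its proof is given in Section~\ref{sec:proofs}.

\begin{theorem}\label{thm:dist}
Let $C$ be a pairwise independent subgroup of $\bits^k$. Let $\mu$ be a $C$-invariant distribution with rational probabilities, such that no $\chi_W$ with $W\ne\emptyset$ is constant on its support. For every $\epsilon>0$ there is a polynomial time reduction from 3SAT with the following properties.
\begin{enumerate}
\item A satisfiable formula is mapped to an instance in which some assignment induces exactly $\mu$.
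\item An unsatisfiable formula is mapped to an $\epsilon$-unbiased instance.
\end{enumerate}
\end{theorem}

Mixing the uniform distribution on $C$ with a small amount of the uniform distribution on $\bits^k$ gives Chan's theorem for the Boolean domain. Other choices of $\mu$ give the results of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $P$ implies a parity, use Lemma~\ref{lem:gauss}. Otherwise Theorem~\ref{thm:dist} applies to the uniform distribution on $P^{-1}(1)$. Hence $P$ is gap-useless and Lemma~\ref{lem:gap} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Let $s=\lceil\log_2(k+1)\rceil$, so that $2^s\le2k$. Choose distinct non-zero $\alpha_1,\dots,\alpha_k\in\F_2^s$ of which the first $s$ form a basis, and let
\[
C=\bigl\{\bigl((-1)^{\ip{\alpha_i,z}}\bigr)_{i\in[k]}:z\in\F_2^s\bigr\}.
\]
This group is pairwise independent. Let $e_i$ be the string whose only $-1$ is in position $i$, and let $P$ accept $C$ and the cosets $e_iC$ for $s<i\le k$. These are at most $2^s(k-s+1)\le2k^2$ strings.

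Suppose that $\chi_W$ is constant on them. The constant is $1$, so $\chi_W(e_i)=1$ for $i>s$ and $W\subseteq[s]$. As $\chi_W=1$ on $C$, we have $\sum_{i\in W}\alpha_i=0$, which forces $W=\emptyset$. Theorem~\ref{thm:dist} and Lemma~\ref{lem:gap} now give the result.
\end{proof}

Codes together with a few errors also underlie the predicates of \cite{Hua14,BG17}. We give two further applications.

\begin{example}
Let $P(x)=R(\chi_{W_1}(x),\dots,\chi_{W_t}(x))$, where every non-empty subfamily of $W_1,\dots,W_t$ has a symmetric difference of size at least three. The strings on which all the $\chi_{W_j}$ equal $1$ form a pairwise independent group that preserves $P$. Thus $P$ is useless on satisfiable instances exactly when it does not imply a parity.
\end{example}

\begin{example}
Every predicate that rejects fewer than $2^k/(4k)$ strings is useless on satisfiable instances. Indeed, the group $C$ above has at least $2^k/(2k)$ cosets, so more than half of them are accepted entirely. No parity is constant on their union.
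\end{example}

\section{The Case of Random Predicates}

For dense predicates we can replace the group by a suitable distribution.

\begin{defn}
A \emph{split distribution} for $P$ is given by a partition $[k]=A\cup B$ into non-empty sets and a distribution $\nu$ on $\bits^A\times(\bits^4)^B$ with rational probabilities. We write a sample as $(x,Y)$, and also view $Y$ as four strings $Y^1,\dots,Y^4\in\bits^B$. We require that
\begin{enumerate}
\item $P(x,Y^t)=1$ for $t=1,\dots,4$,
\item $x$ is uniform and $Y$ is uniform,
\item each single bit $x_i$ is independent of $Y$,
\item $\nu$, as a distribution on $k$ coordinates, has no Abelian embedding.
\end{enumerate}
\end{defn}

\begin{theorem}\label{thm:split}
A predicate that has a split distribution is gap-useless.
\end{theorem}

We prove this in Section~\ref{sec:splitproof}. Let us see how it applies to a random predicate.

\begin{proof}[Proof of Theorem~\ref{thm:random}]
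Take $|A|=\lfloor k/2\rfloor$ and let $\mathcal X$ be the set of pairs $\xi=\{x,-x\}$ with $x\in\bits^A$. Call $\xi$ and $y\in\bits^B$ \emph{compatible} if $P(x,y)=P(-x,y)=1$. These events are independent and have probability $\rho=p^2$. Put $\lambda=2^{-k/8}$ and $\theta=\rho^8/4\ge2^{-k/25}/4$, so that $\lambda=o(\theta^2)$.

Both $\mathcal X$ and $\bits^B$ have at least $2^{k/2-2}$ elements. By Hoeffding's inequality and a union bound over $2^{O(k)}$ events, the following holds with probability $1-o(1)$. For any $s\le8$ distinct elements on one side, the fraction of the other side that is compatible with all of them is within $\lambda$ of $\rho^s$. Assume this, and let $k$ be large.

Form a bipartite graph in which $\xi$ is adjacent to $Y=(Y^1,\dots,Y^4)$ if it is compatible with every $Y^t$. Then:
\begin{itemize}
\item any two $Y$'s have at least $2\theta|\mathcal X|$ common neighbours,
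\item each $\xi$ is adjacent to a fraction $\rho^4\pm4\lambda$ of the $Y$'s,
\item any two distinct $\xi$'s are both adjacent to a fraction $\rho^8\pm4\lambda$ of the $Y$'s.
\end{itemize}

Let $\mathcal S\subset\mathcal X$ have density $\beta\in(0,1)$, and let $\Gamma$ be the fraction of $Y$'s with a neighbour in $\mathcal S$. We claim that $\Gamma>\beta$. If $\beta\le\theta$ then $\Gamma\ge\rho^4-4\lambda>\beta$, and if $\beta>1-\theta$ then $\Gamma=1$. In the remaining case $|\mathcal S|\ge1/\lambda$. Letting $Z$ count the neighbours in $\mathcal S$ of a random $Y$, we get
\[
\Gamma\ge\frac{\E[Z]^2}{\E[Z^2]}\ge\frac{(\rho^4-4\lambda)^2}{\rho^8+5\lambda}\ge1-\frac{13\lambda}{\rho^8}>1-\theta\ge\beta.
\]

Give both sides of the graph the uniform distribution. Put a tiny rational weight on every edge and subtract it from the masses of both endpoints. Hall's condition still holds for the remaining masses: it was strict for all non-empty proper subsets of $\mathcal X$, and no $Y$ is isolated. By the max-flow min-cut theorem the remaining mass can be routed along the edges. We obtain a rational distribution on edges $(\xi,Y)$ with full support and uniform marginals. Choosing $x\in\xi$ uniformly defines $\nu$, and properties 1--3 follow.

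For property 4, suppose that $\sum_i\sigma_i=0$ on the support of $\nu$. Two $Y$'s that differ only at $i\in B$ have a common neighbour, so $\sigma_i$ is constant. Two strings $x$ that differ only at $i\in A$ lie in pairs with a common neighbour, so again $\sigma_i$ is constant. Theorem~\ref{thm:split} and Lemma~\ref{lem:gap} complete the proof.
\end{proof}

\section{Proofs of NP-Hardness}\label{sec:proofs}

It remains to prove Theorems~\ref{thm:dist} and~\ref{thm:split}. We start with the tools that the two proofs share.

\subsection{Background: Label Cover, Noise and Invariance}\label{sec:background}

A Label Cover instance is a bipartite multigraph $(U,V,E)$ with label sets $\Sigma_U,\Sigma_V$ and a surjection $\pi_e:\Sigma_V\to\Sigma_U$ for each edge $e=(u,v)$. A labeling $\sigma$ satisfies $e$ if $\pi_e(\sigma(v))=\sigma(u)$. The value of the instance is the largest fraction of edges satisfied by a labeling.

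\begin{theorem}[\cite{AS98,ALM98,Raz98}]\label{thm:lc}
For every $\gamma>0$ there is a polynomial time reduction from 3SAT to Label Cover, with label sets of size bounded in terms of $\gamma$, that maps satisfiable formulas to instances of value $1$ and unsatisfiable formulas to instances of value at most $\gamma$.
\end{theorem}

\begin{theorem}[\cite{FMW26}]\label{thm:fmw}
Theorem~\ref{thm:lc} holds with the added property that all fibres of all maps $\pi_e$ have size $4$.
\end{theorem}

Suppose that the value is at most $\gamma$ and that each vertex is given a list $\Lambda(\cdot)$ of at most $b$ labels. By choosing a random label from each non-empty list, we see that
\begin{equation}\label{eq:lists}
\Pr_{e=(u,v)}\bigl[\pi_e(\Lambda(v))\cap\Lambda(u)\ne\emptyset\bigr]\le b^2\gamma.
\end{equation}

Now let $\nu$ be a pairwise independent distribution on $\Omega_1\times\dots\times\Omega_k$, where $\Omega_i=\bits^{d_i}$ and $1\le d_i\le4$. Taking $n$ independent samples gives $y_1,\dots,y_k$, where $y_i\in\Omega_i^n$ consists of $n$ \emph{blocks} of bits. Let $r_1,\dots,r_k$ be pairwise independent random variables with finite ranges, such that $(r_i)_i$ is independent of $(y_i)_i$. We consider functions $f_i(y_i,r_i)$ with values in $[-1,1]$.

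For such a function write $f(y,r)=\sum_S\hat f_S(r)\chi_S(y)$, where $S$ ranges over sets of bit positions. Given $\eta\in(0,1)$, define
\[
Tf=\sum_S(1-\eta)^{|S|}\hat f_S\chi_S,\qquad \Inf_a(f)=\sum_{S\text{ meets block }a}\E_r\bigl[\hat f_S(r)^2\bigr].
\]
The function $Tf$ is an average of $f$ over random bit flips, so it also takes values in $[-1,1]$. Since $s(1-\eta)^{2s}\le1/\eta$ for all $s\ge 0$, we have
\begin{equation}\label{eq:total}
\sum_a\Inf_a(Tf)\le1/\eta.
\end{equation}
For a function of $y$ alone, let $\Stab_{1-\delta}(f)=\sum_S(1-\delta)^{m(S)}\hat f_S^2$, where $m(S)$ is the number of blocks that $S$ meets. We need the following case of the main theorem of \cite{BKLM24}. It is stated there for large $n$, and adding dummy blocks gives it for all $n$.

\begin{theorem}[\cite{BKLM24}]\label{thm:bklm}
Suppose that $\nu$ has no Abelian embedding. For every $\epsilon>0$ there is a $\delta\in(0,1)$, independent of $n$, such that if $f_i:\Omega_i^n\to[-1,1]$ satisfy $|\E\prod_if_i(y_i)|\ge\epsilon$, then $\Stab_{1-\delta}(f_i)\ge\delta$ for every $i$.
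\end{theorem}

\begin{lemma}\label{lem:noise}
Suppose that $\nu$ has no Abelian embedding. For every $\epsilon>0$ there is an $\eta>0$, depending only on $\nu$ and $\epsilon$, such that $|\E\prod_if_i-\E\prod_iTf_i|\le\epsilon$.
\end{lemma}

\begin{proof}
Fix the $r_i$ and take $\delta$ from Theorem~\ref{thm:bklm} with error $\epsilon/(2k)$. The function $g=(f_i-Tf_i)/2$ takes values in $[-1,1]$, and
\[
\Stab_{1-\delta}(g)\le\sup_{s\ge0}\,(1-\delta)^{s/4}(\eta s)^2,
\]
which is less than $\delta$ for small $\eta$. Replacing the $f_i$ by $Tf_i$ one at a time therefore costs at most $\epsilon/k$ per step.
\end{proof}

Call $K\subseteq[k]$ \emph{dependent} if the marginal of $\nu$ on $K$ is not uniform. A dependent set has at least three elements.

\begin{lemma}\label{lem:inv}
Let $D$ be a set of blocks. Suppose that for every $a\in D$ and every dependent $K$ there is an $i\in K$ with $\Inf_a(Tf_i)\le\tau$. Then drawing the blocks in $D$ uniformly from $\prod_i\Omega_i$, instead of from $\nu$, changes $\E\prod_iTf_i$ by at most $4^kk\sqrt\tau/\eta$.
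\end{lemma}

\begin{proof}
We switch one block $a\in D$ at a time. In every hybrid distribution the variables $(y_i,r_i)$ are pairwise independent and keep their marginals. Write $Tf_i=M_i+\Delta_i$, where $M_i$ is the average of $Tf_i$ over block $a$ of $y_i$. Then $|M_i|\le1$, $|\Delta_i|\le2$ and $\|\Delta_i\|_2^2=\Inf_a(Tf_i)$. Expand
\[
\prod_iTf_i=\sum_{K\subseteq[k]}\prod_{i\in K}\Delta_i\prod_{i\notin K}M_i.
\]
The term $K=\emptyset$ is not affected by the switch. Any other term has mean zero if block $a$ is uniform on the coordinates in $K$. So only dependent sets contribute, and only before the switch.

For a dependent $K$, pick $i\in K$ with $\Inf_a(Tf_i)\le\tau$ and two further elements $i',i''\in K$. As $\Delta_{i'}$ and $\Delta_{i''}$ are independent, the mean of the term is in absolute value at most
\[
2^k\|\Delta_i\|_2\|\Delta_{i'}\Delta_{i''}\|_2=2^k\|\Delta_i\|_2\|\Delta_{i'}\|_2\|\Delta_{i''}\|_2\le2^k\sqrt\tau\sum_{h=1}^k\Inf_a(Tf_h).
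\]
Now sum over $K$ and $a$, and use (\ref{eq:total}).
\end{proof}

\subsection{Correlations along a Chain of Subgroups}

All groups in this section are subgroups of Boolean cubes. In particular every element is its own inverse, and characters take values $\pm1$.

\begin{defn}
A function $G$ on a group $H$ has \emph{order $m$} if it can be written as
\[
G(x)=\E_{z\in Z}\Bigl[h_0(z)\prod_{i=1}^mh_i(z\phi_i(x))\Bigr]
\]
for a group $Z$, homomorphisms $\phi_i:H\to Z$ and functions $h_i:Z\to[-1,1]$.
\end{defn}

Such a function takes values in $[-1,1]$. If $G$ has order $m$ on $H\times H'$, then $G(\cdot,x')$ has order $m$ on $H$ for each fixed $x'$, since the shifts $\phi_i(1,x')$ can be absorbed into the $h_i$. Functions of bounded order arise for us as follows.

\begin{lemma}\label{lem:order}
Let $C\le\bits^k$ be pairwise independent. Let $r_1,\dots,r_k\in\bits^n$ be the rows of a matrix whose columns are independent uniform elements of $C$. For any $h_i:\bits^n\to[-1,1]$, the function
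\[
G(r)=\E\Bigl[\prod_{i=2}^kh_i(r_i)\Bigm|r_1=r\Bigr]
\]
has order $k-1$.
\end{lemma}

\begin{proof}
Let $Z\le C^n$ consist of the matrices whose first row is all ones. For each $i\ge2$ choose $c^i\in C$ with $c^i_1=-1$ and $c^i_i=1$. Let $\kappa_i(r)\in C^n$ have the column $c^i$ where $r$ is $-1$, and the all-ones column elsewhere. Then $\kappa_i$ is a homomorphism, the first row of $\kappa_i(r)$ is $r$, and its $i$th row is all ones.

Given $r_1=r$, the matrix is distributed as $z\kappa_2(r)$ with $z$ uniform in $Z$. Its $i$th row equals the $i$th row of $z\phi_i(r)$, where $\phi_i(r)=\kappa_2(r)\kappa_i(r)\in Z$. This is the required form.
\end{proof}

An arbitrary bounded function can behave in unrelated ways on the members of a rapidly growing chain of subgroups. The key to our analysis is that a function of bounded order cannot.

\begin{lemma}\label{lem:chain}
Let $H_1\le\dots\le H_L\le H$ and $J\subseteq[L]$. For $l\in J$ let $\chi_l$ be a character of $H_l$, and suppose that $\chi_{l'}|_{H_l}\ne\chi_l$ whenever $l<l'$ are in $J$. Then every $G$ of order $m$ on $H$ satisfies
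\[
\frac1L\sum_{l\in J}\Bigl|\E_{x\in H_l}[\chi_l(x)G(x)]\Bigr|\le3L^{-2^{-m}}.
\]
\end{lemma}

\begin{proof}
We use induction on $m$. If $m=0$ then $G$ is constant. Only trivial characters contribute, and at most one $\chi_l$ is trivial, so the left-hand side is at most $1/L$.

Let $m\ge1$ and denote the left-hand side by $X$. For suitable signs $s_l$,
\[
X=\E_z\Bigl[h_0(z)\cdot\frac1L\sum_{l\in J}s_l\E_{x\in H_l}\chi_l(x)\prod_{i=1}^mh_i(z\phi_i(x))\Bigr].
\]
Cauchy--Schwarz in $z$ gives $X^2\le L^{-2}\sum_{l,l'\in J}|X_{l,l'}|$, where
\[
X_{l,l'}=\E_{x\in H_l,\,x'\in H_{l'}}\Bigl[\chi_l(x)\chi_{l'}(x')\E_z\prod_{i=1}^mh_i(z\phi_i(x))\,h_i(z\phi_i(x'))\Bigr].
\]
The diagonal terms contribute at most $1/L$. For $l<l'$ write $x'=xd$. Since $H_l\le H_{l'}$, the element $d$ is uniform in $H_{l'}$ and independent of $x$. Put $h_i^d(z)=h_i(z)h_i(z\phi_i(d))$ and $G_d(x)=\E_z\prod_{i=1}^mh_i^d(z\phi_i(x))$. Then
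\[
|X_{l,l'}|\le\E_{d\in H_{l'}}\Bigl|\E_{x\in H_l}[\chi_l(x)\chi_{l'}(x)G_d(x)]\Bigr|.
\]
Substituting $z\phi_m(x)$ for $z$ makes the $m$th factor independent of $x$, so $G_d$ has order $m-1$. For fixed $l'$, the characters $\chi_l\cdot\chi_{l'}|_{H_l}$ with $l\in J$ and $l<l'$ again satisfy the hypothesis of the lemma. By induction, $\frac1L\sum_{l<l'}|X_{l,l'}|\le3L^{-2^{-(m-1)}}$ for each $l'$. Hence
\[
X^2\le\frac1L+6L^{-2^{-(m-1)}}\le9L^{-2^{-(m-1)}}.\qedhere
\]
\end{proof}

\subsection{The Test for Invariant Distributions}

We now prove Theorem~\ref{thm:dist}. The distribution $\mu$ is pairwise independent, and by Lemma~\ref{lem:embed} it has no Abelian embedding. Given $\epsilon$, choose constants in the following order.
\begin{enumerate}
\item Take $\eta$ from Lemma~\ref{lem:noise} for $\nu=\mu$ and error $\epsilon/4$.
\item Take $\tau$ with $4^kk\sqrt\tau/\eta\le\epsilon/4$, and put $b=\lceil k/(\eta\tau)\rceil$ and $\theta=2^{-b}\epsilon/4$.
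\item Take $L\ge2$ with $3L^{-2^{-(k-1)}}\le\theta^2/2$, and then $\gamma$ with $L^2b^2\gamma\le\epsilon/4$.
\item Apply Theorem~\ref{thm:lc} with this $\gamma$. Put $\Sigma_l=\Sigma_V^{l-1}\times\Sigma_U^{L-l}$ for $l\in[L]$, and $H=\bits^{\Sigma_L}$.
\item Take $N\ge2$ with $|H|/N\le\theta^2/2$.
\end{enumerate}

A \emph{chain} is a sequence of $L-1$ edges $e_t=(u_t,v_t)$. Its \emph{question} on layer $l$ is
\[
q_l=(v_1,\dots,v_{l-1},u_l,\dots,u_{L-1}),
\]
and this question has label set $\Sigma_l$. For $l\le l'$ the chain defines a surjection $\pi_{l',l}:\Sigma_{l'}\to\Sigma_l$, which applies $\pi_{e_t}$ in the coordinates $l\le t<l'$. These maps compose in the natural way. A labeling $\sigma$ gives each question a label $\sigma(q_l)$, and if $\sigma$ satisfies all edges then $\pi_{l',l}(\sigma(q_{l'}))=\sigma(q_l)$.

A \emph{query} is a pair $(q,x)$, where $q$ is a question on some layer $l$ and $x\in\bits^{\Sigma_l}$. The proof consists of $k$ separate tables $f_1,\dots,f_k$, each with one bit for every $N$-tuple of queries. We fold each table by two rules, which apply to each of the $N$ positions.
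\begin{itemize}
\item[(F1)] Replacing $(q,x)$ by $(q,-x)$ negates the entry.
\item[(F2)] If $q_l$ and $q_L$ come from a common chain, replacing $(q_l,x)$ by $(q_L,x\circ\pi_{L,l})$ does not change the entry.
\end{itemize}
The variables of our instance are the classes of entries under these signed identifications, and they can be computed in polynomial time. For a labeling $\sigma$ that satisfies all edges, the \emph{honest} tables
\[
f_i\bigl((q^1,x^1),\dots,(q^N,x^N)\bigr)=\prod_{j=1}^Nx^j(\sigma(q^j))
\]
obey both rules. So if the rules identify some entry with its own negation, the formula is unsatisfiable. In that case we output all $2^k$ sign patterns on $k$ variables, which is a $0$-unbiased instance. Otherwise assignments correspond exactly to tables that obey the rules, and we output the distribution on tuples in Figure~\ref{fig:test}. This instance has polynomial size, and its tuples involve distinct variables because the tables are separate.

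\begin{figure}[hbt]
\centering
\fbox{\begin{minipage}{0.93\textwidth}
\begin{enumerate}
\item Pick $N$ independent uniform chains, with questions $q^j_l$ and projections $\pi^j_{l',l}$. Pick $j\in[N]$ and $l\in[L]$ uniformly.
\item For each $a\in\Sigma_l$, independently draw $(y_1(a),\dots,y_k(a))$ from $\mu$.
\item For each $j'\ne j$ and $a\in\Sigma_L$, independently draw $(x^{j'}_1(a),\dots,x^{j'}_k(a))$ uniformly from $C$.
\item The $i$th literal is the entry of $f_i$ that has $(q^j_l,y_i)$ in position $j$, and $(q^{j'}_L,x^{j'}_i)$ in every position $j'\ne j$.
\end{enumerate}
\end{minipage}}
\caption{The test for a $C$-invariant distribution $\mu$.}\label{fig:test}
\end{figure}

\begin{lemma}
If the Label Cover instance has value $1$, then the honest tables induce $\mu$.
\end{lemma}

\begin{proof}
The string read is the product of a sample from $\mu$, coming from position $j$, and $N-1$ independent elements of $C$. By invariance it has distribution $\mu$.
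\end{proof}

\begin{lemma}
If the Label Cover instance has value at most $\gamma$, then the instance is $\epsilon$-unbiased.
\end{lemma}

\begin{proof}
Fix tables that obey the rules, and a non-empty $W\subseteq[k]$. By symmetry we may assume that $1\in W$. Replace the tables $f_i$ with $i\notin W$ by the constant $1$.

Fix the $N$ chains for the moment. Let $F:H^N\to\bits$ be the table $f_1$ at the questions $q_L^1,\dots,q_L^N$. For given $j$ and $l$, write $r_i=(x_i^{j'})_{j'\ne j}$ and let $f_i^{j,l}(y_i,r_i)$ be the $i$th bit read. The function $f_i^{j,l}$ depends on the $j$th chain only through $q^j_l$. By (F2), $f_1^{j,l}(y,r)$ is the value of $F$ with $y\circ\pi^j_{L,l}$ in position $j$ and $r$ in the other positions. The bias we must bound is the average, over the chains and over $j$ and $l$, of
\[
\beta_{j,l}=\E\prod_{i=1}^kf_i^{j,l}(y_i,r_i).
\]

\medskip\noindent\textbf{Step 1: one character for each layer.}
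We are in the setting of Section~\ref{sec:background}, with one bit per block. Let
\[
\Lambda_{j,l}=\{a\in\Sigma_l:\Inf_a(Tf_i^{j,l})>\tau\text{ for some }i\}.
\]
By (\ref{eq:total}) this set has at most $b$ elements. Let $g_i$ be the average of $Tf_i^{j,l}$ over the bits of $y_i$ outside $\Lambda_{j,l}$. Lemma~\ref{lem:noise}, followed by Lemma~\ref{lem:inv} with $D=\Sigma_l\setminus\Lambda_{j,l}$, gives
\[
\Bigl|\beta_{j,l}-\E\prod_ig_i(y_i,r_i)\Bigr|\le\epsilon/2.
\]
Writing $\hat f_S$ for the coefficients of $f_1^{j,l}$, we have
\[
g_1(y,r)=\sum_{S\subseteq\Lambda_{j,l}}(1-\eta)^{|S|}\hat f_S(r)\chi_S(y),
\]
and $\hat f_\emptyset=0$ by (F1). If $\Lambda_{j,l}$ is empty then $g_1=0$. Otherwise insert this expansion, and fix the set $S$ and the values of $y_1,\dots,y_k$ for which the expectation over $(r_i)$ is largest in absolute value. We obtain a non-empty $S=S_{j,l}\subseteq\Lambda_{j,l}$ and functions $h_i$ with values in $[-1,1]$ such that
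\[
|\beta_{j,l}|\le\frac\epsilon2+2^b\,\E\Bigl[\hat f_S(r_1)\prod_{i=2}^kh_i(r_i)\Bigr]=\frac\epsilon2+2^b\,\E_r\bigl[\hat f_S(r)G_{j,l}(r)\bigr].
\]
Here a sign has been absorbed into $h_2$, and $G_{j,l}$ is the function of order $k-1$ on $H^{N-1}$ given by Lemma~\ref{lem:order}.

We rewrite this in terms of $F$. Let $H_{j,l}\le H$ be the subgroup of all strings $y\circ\pi^j_{L,l}$. As the projection is onto, $\chi_{j,l}(y\circ\pi^j_{L,l})=\chi_{S_{j,l}}(y)$ defines a character of $H_{j,l}$. Let $\psi_{j,l}:H\to\R$ equal $\chi_{j,l}\cdot|H|/|H_{j,l}|$ on $H_{j,l}$, and zero elsewhere. When $\Lambda_{j,l}$ is empty, put $\psi_{j,l}=0$ and $G_{j,l}=0$. In all cases $\E|\psi_{j,l}|\le1$, $\E[\psi_{j,l}^2]\le|H|$, and
\begin{equation}\label{eq:beta}
|\beta_{j,l}|\le\frac\epsilon2+2^b\E_{x\in H^N}\bigl[F(x)\,\psi_{j,l}(x^j)\,G_{j,l}(x^{-j})\bigr],
\end{equation}
where $x^{-j}$ is $x$ without its $j$th component.

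\medskip\noindent\textbf{Step 2: the characters are inconsistent.}
Call $j$ \emph{good} if $\pi^j_{l',l}(\Lambda_{j,l'})\cap\Lambda_{j,l}=\emptyset$ for all $l<l'$. To estimate the probability of this over the chains, fix $l<l'$ and fix all edges except the edge $e_l=(u_l,v_l)$ of the $j$th chain. Then $\Lambda_{j,l}$ is a function of $u_l$, and $\Lambda_{j,l'}$ is a function of $v_l$. Applying (\ref{eq:lists}) to the $l$th coordinates of the labels in these lists bounds the probability of an intersection by $b^2\gamma$. So $j$ fails to be good with probability at most $L^2b^2\gamma\le\epsilon/4$.

Let $j$ be good. We have $H_{j,1}\le\dots\le H_{j,L}$. For layers $l<l'$ with non-empty lists, the restriction of $\chi_{j,l'}$ to $H_{j,l}$ is given by a subset of $\pi^j_{l',l}(S_{j,l'})$. This subset is disjoint from the non-empty set $S_{j,l}$, so the restriction differs from $\chi_{j,l}$. Lemma~\ref{lem:chain} and the choice of $L$ give
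\begin{equation}\label{eq:good}
\frac1L\sum_{l=1}^L\Bigl|\E_{x\in H}[\psi_{j,l}(x)G(x)]\Bigr|\le\frac{\theta^2}2\qquad\text{for every $G$ of order $k-1$ on $H$.}
\end{equation}

\medskip\noindent\textbf{Step 3: averaging over the position.}
Keep the chains fixed. For good $j$ let
\[
t_j(x)=\frac1L\sum_{l=1}^L\psi_{j,l}(x^j)G_{j,l}(x^{-j}),
\]
and for other $j$ let $t_j=0$. Then $\|t_j\|_2^2\le|H|$. For distinct good $j$ and $j'$, integrating first over $x^j$ gives
\[
\ip{t_j,t_{j'}}=\frac1L\sum_{l'}\E_{x^{-j}}\Bigl[\psi_{j',l'}(x^{j'})\cdot\frac1L\sum_lG_{j,l}(x^{-j})\,\E_{x^j}\bigl[\psi_{j,l}(x^j)G_{j',l'}(x^{-j'})\bigr]\Bigr].
\]
For fixed $l'$ and $x^{-j}$, the map $x^j\mapsto G_{j',l'}(x^{-j'})$ has order $k-1$ and does not depend on $l$. By (\ref{eq:good}) and $|G_{j,l}|\le1$, the average over $l$ is at most $\theta^2/2$ in absolute value. Since $\E|\psi_{j',l'}|\le1$, we get $|\ip{t_j,t_{j'}}|\le\theta^2/2$. Consequently
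\[
\Bigl\langle F,\frac1N\sum_jt_j\Bigr\rangle^2\le\Bigl\|\frac1N\sum_jt_j\Bigr\|_2^2\le\frac{|H|}N+\frac{\theta^2}2\le\theta^2.
\]

Use (\ref{eq:beta}) for the good $j$, and $|\beta_{j,l}|\le1$ for the others. The average of $|\beta_{j,l}|$ over $j$ and $l$ is at most $\epsilon/2+2^b\theta$ plus the fraction of $j$ that are not good. Averaging over the chains, the bias is at most $\epsilon/2+\epsilon/4+\epsilon/4=\epsilon$.
\end{proof}

The two lemmas together prove Theorem~\ref{thm:dist}.

\subsection{The Test for Split Distributions}\label{sec:splitproof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
A split distribution $\nu$ is pairwise independent, and each of its dependent sets meets both $A$ and $B$. Take $\eta$ from Lemma~\ref{lem:noise} with error $\epsilon/3$, and take $\tau$ with $4^kk\sqrt\tau/\eta\le\epsilon/3$. Put $b=\lceil4k/(\eta\tau)\rceil$, and apply Theorem~\ref{thm:fmw} with $\gamma=\epsilon/(3b^2)$.

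There is a table $f_{i,u}$ on $\bits^{\Sigma_U}$ for each $i\in A$ and $u\in U$, and a table $f_{i,v}$ on $\bits^{\Sigma_V}$ for each $i\in B$ and $v\in V$. All tables are folded so as to be odd. Pick an edge $e=(u,v)$ and an independent sample $(x(a),Y(a))$ from $\nu$ for each $a\in\Sigma_U$. For $i\in A$ let $y_i(a)=x_i(a)$. For $i\in B$ let $y_i$ take the value $Y_i^t(a)$ on the $t$th label of $\pi_e^{-1}(a)$. The tuple consists of the entries $f_{i,u}(y_i)$ for $i\in A$ and $f_{i,v}(y_i)$ for $i\in B$.

If $\sigma$ satisfies all edges, let each table evaluate its argument at the label of its vertex. The string read is then $(x(a),Y^t(a))$ for some $a$ and $t$, and $P$ accepts it.

Now let the value be at most $\gamma$. Fix odd tables and a non-empty $W$, and replace the tables with $i\notin W$ by the constant $1$. Let $\Lambda(u)$ contain the labels with influence above $\tau$ on some $Tf_{i,u}$. Let $\Lambda(v)$ contain the labels whose single bit has influence above $\tau/4$ on some $Tf_{i,v}$. These lists do not depend on the edge, and by (\ref{eq:total}) they have size at most $b$. By (\ref{eq:lists}), all but a fraction $\epsilon/3$ of the edges satisfy $\pi_e(\Lambda(v))\cap\Lambda(u)=\emptyset$.

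Fix such an edge and use the fibres of $\pi_e$ as blocks. The influence of a block is at most the sum of the influences of its bits. So each block has influence at most $\tau$ either for all $i\in A$ or for all $i\in B$, and Lemma~\ref{lem:inv} applies with $D$ the set of all blocks. Together with Lemma~\ref{lem:noise}, it shows that the bias on this edge is within $2\epsilon/3$ of the product of the means of the $k$ functions. That product is zero, because the tables with $i\in W$ are odd. The total bias is therefore at most $\epsilon$.
\end{proof}

\section{Concluding Remarks}

We have characterized uselessness on satisfiable instances for predicates that are invariant under a pairwise independent group, and we have shown that almost all predicates are useless in this sense. We do not have a characterization that covers every predicate. In particular, our first test needs the accepted strings to include whole cosets. It does not cover a single coset with a few strings added, such as the predicate ``not two'', which H{\aa}stad \cite{Has14} proved approximation resistant on satisfiable instances.

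The same restriction is responsible for the exponent in Theorem~\ref{thm:sparse}. A pairwise independent group has $2^s\ge k+1$ elements, and at least $k-s+1$ of its cosets are needed to avoid all parities. So Theorem~\ref{thm:main} cannot go below $\Omega(k^2)$ accepted strings. Whether $O(k)$ can be reached under $\mathrm{P}\ne\mathrm{NP}$ remains open.

Finally, both tests use folding, and it would be interesting to have analogues for instances without negations.

\end{document}
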